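# Rare region induced quasiparticle decay at the nodes of disordered three-dimensional Dirac and Weyl semimetals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the disorder-averaged Green function near the nodes of the lattice Weyl semimetal in which Pixley, Huse, and Das Sarma numerically found a rare region density of states (DOS). For Gaussian disorder of strength $W\to0$, we prove that the nodal quasiparticles decay at a rate $\gamma=\exp[-(S+o(1))/W^2]$. Here $S$ is the least action of a potential that binds a zero-energy state. The damping is asymptotically independent of momentum and energy in a window much wider than $\gamma$, so the spectral function becomes exactly Lorentzian. In the same window the DOS is flat and has the same exponent $S$. The results hold at an energy resolution exponentially finer than the linewidth. They include all multiple scattering between rare regions and use no saddle-point or $T$-matrix approximation.

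## I. INTRODUCTION

Short-range potential disorder is perturbatively irrelevant at a three-dimensional Dirac or Weyl node [1]. Perturbation theory therefore gives a vanishing DOS and undamped quasiparticles at the node, up to a critical disorder strength. Nandkishore, Huse, and Sondhi [2] argued that both predictions fail, because rare regions bind resonances at zero energy. Pixley, Huse, and Das Sarma [3] found these states numerically in a lattice model. They observed a flat background DOS with $\log\rho(0)\propto-1/W^2$, concluded that the critical point is avoided, and expected a quasiparticle lifetime of order $1/\rho(0)$.

We first review what has been learned since. Buchhold, Diehl, and Altland [4] argued that fluctuations cancel the rare region contribution, so that the node survives. Numerics on a single cone disagreed [5]. Recently Wilson [6] carried out the saddle-point expansion for a continuum cone through one loop, and obtained a nonzero $\rho(0)$ with its exponent and prefactor. The DOS alone, however, does not decide the fate of the node, since a small density of bound states could coexist with sharp quasiparticles.

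The closest work on this question is by Pixley *et al.* [7] (see also Ref. [8]). They found an exponentially small linewidth numerically for $W\ge0.625$, and obtained one from the $T$-matrix of dilute square wells. As they note, that approximation neglects hybridization between rare regions and is expected to fail for $|E|\lesssim\rho(0)$. These are the energies at which the nodal line shape forms. Among rigorous results, Wegner's argument [9] gives positivity of the DOS but no linewidth, and Ref. [10] treats a hierarchical approximation.

In this paper we solve the problem at weak disorder for the model of Ref. [3]. We establish three facts:

1. The nodal linewidth is nonzero, and we determine its exact exponent.
2. The line shape is asymptotically Lorentzian, including at $|E|\lesssim\rho(0)$.
3. The DOS has a flat plateau with the same exponent, so the relation $\tau\sim1/\rho(0)$ holds to exponential accuracy.

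## II. MODEL AND METHODS

### A. Model and main result

Let $H=H_0+V$ act on $\ell^2(\mathbb Z^3;\mathbb C^2)$, where $H_0$ has symbol $h(k)=\sum_\mu\sigma_\mu\sin k_\mu$. The $V_x$ are independent centered Gaussians of variance $W^2$. This is the two-component model of Ref. [3] with unit hopping, and the Dirac model there consists of two copies. The clean energy $d(k)=(\sum_\mu\sin^2k_\mu)^{1/2}$ vanishes at the eight nodes $K\in\{0,\pi\}^3$.

The spin rotation $\Omega(x)=i^{x_1+x_2+x_3}\sigma_1^{x_1}\sigma_2^{x_2}\sigma_3^{x_3}$ turns $H_0$ into two copies of a real scalar operator with hopping $\pm1/2$. Its inverse $g_0$ connects only sites of opposite parity. Up to signs and scale, $g_0$ is a discrete gradient of the lattice Coulomb potential, so $|g_0(x,y)|\le C(1+|x-y|)^{-2}$ [11]. Define
$$
\Lambda=\|g_0\|_{\ell^{4/3}\to\ell^4},\qquad S=\Lambda^{-2},\qquad \lambda=e^{-S/W^2}.\tag{1}
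$$
Young's inequality gives $S>0$. Since $|g_0|=1/3$ on nearest neighbors, $S\le3\sqrt6/2$. For a real potential $v$, Hölder's inequality on the two sublattices gives
$$
\|(vg_0)^2\|_{\ell^{4/3}\to\ell^{4/3}}\le\Lambda^2\|v_{\rm even}\|_2\|v_{\rm odd}\|_2\le\|v\|_2^2/(2S).\tag{2}
$$
Thus no potential of action $\|v\|_2^2/2<S$ binds a zero-energy state. Section IV shows that this threshold is sharp.

For $z=E+i\eta$, let $G=(H-z)^{-1}$, and let $\mathcal G(k,z)$ be the $2\times2$ symbol of its average $\mathbb EG$. The DOS at resolution $\eta$ is
$$
\rho_\eta(E)=\frac1\pi\int\frac{d^3k}{(2\pi)^3}\,\mathrm{tr}\,\mathrm{Im}\,\mathcal G(k,E+i\eta).
$$
For a matrix $X$ we write $X=\mathrm{Re}X+i\,\mathrm{Im}X$ with both parts Hermitian, and $|X|$ for its Hilbert–Schmidt norm. Constants $C,c$ do not depend on $W$.

**Theorem.** *There are functions $\gamma(W)$ and $\rho_0(W)$ with*
$$
\lim_{W\to0}W^2\log\gamma=\lim_{W\to0}W^2\log\rho_0=-S\tag{3}
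$$
*such that the following hold for small $W$, uniformly in $|E|\le\lambda^{0.7}$ and $\lambda^{1.001}\le\eta\le\lambda^{0.7}$.*

*(a) If $d(k)\le\lambda^{0.7}$, then*
$$
\mathcal G(k,z)^{-1}=h(k)-z-i\gamma+\mathcal E,\tag{4}
$$
*where $|\mathrm{Re}\,\mathcal E|\le W(d(k)+|z|)+\lambda^{1.001}$ and $|\mathrm{Im}\,\mathcal E|\le W\eta+\lambda^{1.001}$.*

*(b) $\rho_\eta(E)=(1+o(1))\rho_0+O(\eta)$.*

By (3), the smallest allowed $\eta$ is exponentially smaller than $\gamma$ and $\rho_0$.

**Corollary.** *Fix a node $K$ and $q\in\mathbb R^3$. Put $k=K+\gamma q$ and $h_K(q)=\sum_\mu\sigma_\mu q_\mu\cos K_\mu$. For every $s\ge0$,*
$$
\lim_{W\to0}\mathbb E\langle k|e^{-iHs/\gamma}|k\rangle=e^{-s}e^{-ish_K(q)}.\tag{5}
$$

Indeed, (4) gives $\gamma\mathcal G(k,\gamma\hat z)\to(h_K(q)-\hat z-i)^{-1}$ whenever $\mathrm{Im}\,\hat z>0$. The rescaled spectral measures therefore converge weakly to Lorentzians of unit half-width, and (5) is their Fourier transform.

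### B. Twisted boundary conditions and a Ward identity

The Combes–Thomas bound [12] states that $|G_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}$ for $0<\eta\le1$ and any real potential. We may therefore work on a torus of side $L=\lceil\lambda^{-2}\rceil$, with errors smaller than every power of $\lambda$. We absorb the momentum into a twist, so that $H_0$ has symbol $h(k+\cdot)$. All estimates are uniform in $k$.

A *field* is a translation-covariant random function $u(x)\in\mathbb C^{2\times2}$. Set $\langle u,v\rangle=\mathbb E\,u(0)^*v(0)$ and $\|u\|_p^p=\mathbb E|u(0)|^p$. By translation invariance, $H$ is symmetric for this pairing. With $1$ the constant identity field, $\mathcal G=\langle1,G1\rangle$. Define
$$
A=\mathcal G^{-1},\qquad\psi_z=(G1)A,
$$
so that $\mathbb E\psi_z=1$ and $(H-z)\psi_z=A$. Thus $\psi_z$ is a dressed plane wave. Cauchy–Schwarz applied to $\langle(H-\bar z)1,G1\rangle=1$ gives $\mathrm{Im}\,\mathcal G\ge c\eta$, and hence $|A|\le C/\eta$.

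Take two such problems, with possibly different twists, energies, or covariant potentials. Since $A(\bar z)=A(z)^*$,
$$
A(z)-A'(z')=\big\langle\psi'_{\bar z'},[(H-z)-(H'-z')]\psi_z\big\rangle.\tag{6}
$$
In particular $\mathrm{Im}\,A=-\eta\langle\psi_z,\psi_z\rangle$.

We also use the following symmetry:

**(S)** *$A(K,i\eta)$ is an imaginary multiple of the identity, and is the same at all eight nodes.*

To see this, note that rotations by $\pi$ make $A(0,z)$ commute with every $\sigma_\mu$. Inversion combined with $V\to-V$ gives $A(0,z)=-A(0,-z)$. The other nodes follow from $h(k+(\pi,\pi,0))=\sigma_3h(k)\sigma_3$, its permutations, and $h(k+(\pi,\pi,\pi))=-h(k)$.

### C. Separating the rare regions

Put $\kappa=1/\log(1/W)$, $a^2=2(1-\kappa)S$, and $R=\lceil W^{-1/2}\rceil$. Let $B_x$ be the cube of radius $R$ about $x$, let $B=B_0$, and let $m_x=\|V\|_{\ell^2(B_x)}$. Call $x$ *rare* if $m_x>a$. Define
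$$
\tilde V_x=V_x\min(1,a/m_x),\qquad U=V-\tilde V.\tag{7}
$$
Tildes denote quantities of the reference Hamiltonian $\tilde H=H_0+\tilde V$, which also obeys (6) and (S). The potential $U$ lives on the rare sites. The construction has three properties.

**(P1)** $\|\tilde V\|_{\ell^2(Q)}\le a$ on every cube $Q$ of sup-norm diameter at most $R$. Indeed, $Q\subset B_x$ for all $x\in Q$.

**(P2)** The map $V\mapsto\tilde V$ is 4-Lipschitz in $\ell^2$. Indeed, $|\delta\tilde V_x|\le|\delta V_x|+|V_x|\,\|\delta V\|_{\ell^2(B_x)}/m_x$. Covering $B_y$ by eight cubes as in (P1) gives $\sum_{x\in B_y}V_x^2/m_x^2\le8$, so the constant is at most $1+\sqrt8$.

**(P3)** Let $p_W$ be the density of $V_B$. For $\|v\|_2\ge a$,
$$
p_W(v)\le W^{-|B|}e^{-a^2(W^{-2}-1)/2}p_1(v)=\lambda^{1-o(1)}p_1(v).\tag{8}
$$

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\lambda^n)$ for every $n$. As in random matrix theory, we write $X\prec Y$ if $|X|\le\lambda^{-\epsilon}Y$ w.o.p. for every $\epsilon>0$. A quantity is *negligible* if it is $\prec\lambda^n$ for every $n$.

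Every variable below has $L^p$ norms at most $C_p\lambda^{-C}$. For deterministic $Y$, the relation $X\prec Y$ is therefore equivalent to the same bound on all $L^p$ norms of $X$. Powers of $R$, $1/W$, and $\max_x|V_x|$ are $\prec1$. By (8), $\mathbb P(0\text{ is rare})\prec\lambda$ and $\mathbb E|U_0|^p\prec\lambda$.

Finally, we fix
$$
\eta_1=\lambda^{1/30},\qquad z_1=i\eta_1,\qquad R_1=\eta_1^{-2},
$$
$$
\mathcal D=\{|E|\le\lambda^{0.7},\ \lambda^{1.001}\le|\eta|\le\eta_1\}.
$$
Green functions at $z_1$ are negligible beyond distance $R_1$.

## III. GREEN FUNCTION OF $H$

### A. Perturbatively dressed Dirac states

Write $\|X\|_*=\max_x(\sum_y|X_{yx}|^2)^{1/2}$. For functions of $\tilde H$, rows and columns give the same value. The first lemma says that the reference system behaves as a semimetal.

**Lemma 1.** *Let $M=C_0\log(1/W)$, with $C_0$ a suitable constant. For $z\in\mathcal D$:*

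*(a) $\|\tilde G(z)\|_*\le2M$ w.o.p., and $\|\tilde G(z)-\tilde G(z_1)\|_*\prec\eta_1^{1/2}$.*

*(b) $\|\tilde\psi_z-1\|_p\le C_pWM$, and $\tilde\psi_z-\tilde\psi_{z_1}\prec\eta_1^{1/2}$.*

*(c) $\tilde A=h(k)-z+O(W^2M^2(d(k)+|z|))$, and $\mathrm{Im}\,\tilde A=-\eta(1+O(W^2M^2))$.*

The proof is in Appendix A. It combines (6) with Gaussian concentration. Related methods appear in stochastic homogenization [13] and in work on the Anderson model [14].

### B. Rare regions

By (6), the rare regions change the inverse Green function by
$$
\Delta(k,z):=A-\tilde A=\langle\tilde\psi_{\bar z},U\psi_z\rangle.\tag{9}
$$
This formula is exact, and $\psi_z$ contains all scattering between rare regions. The key fact is that (9) hardly depends on $z$.

**Lemma 2.** *There is a matrix $T(k)\prec\lambda$ such that, for all $z,\zeta\in\mathcal D$ with $\mathrm{Im}\,z>0$,*
$$
\langle\tilde\psi_\zeta,U\psi_z\rangle-T(k)\prec\lambda^{1.0015}.\tag{10}
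$$

The proof is in Appendix B. The lemma allows us to evaluate $\Delta$ at the much larger broadening $z=z_1$.

Let $w=\psi_z-\tilde\psi_z$. This field has mean zero and satisfies
$$
(\tilde H-z)w=\Delta-U\psi_z,\qquad(H-z)w=\Delta-U\tilde\psi_z.\tag{11}
$$
Pair the first equation with $w$ and take imaginary parts. Since $\langle\psi_z,U\psi_z\rangle$ is Hermitian, we get $\eta\langle w,w\rangle=-\mathrm{Im}\langle\tilde\psi_z,U\psi_z\rangle$. Define
$$
\Gamma(k)=\eta_1\langle w,w\rangle\big|_{z=z_1}\ge0,\qquad\gamma=\tfrac12\mathrm{tr}\,\Gamma(0).\tag{12}
$$
Lemma 2 then gives, for all $k$ and all $z\in\mathcal D$ with $\eta>0$,
$$
\Gamma(k)\prec\lambda,\qquad\mathrm{Im}\,\Delta(k,z)+\Gamma(k)\prec\lambda^{1.0015}.\tag{13}
$$
By (S), it follows that $\Delta(K,z_1)+i\gamma\prec\lambda^{1.0015}$ at every node.

It remains to control the dependence on $k$. At $z=\pm z_1$, pairing the second equation of (11) with $w$ gives
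$$
\|w\|_2\le C\eta_1^{-1}\|U\tilde\psi_z\|_2\prec\lambda^{7/15}.\tag{14}
$$
Now apply (6) with twists $k$ and $K$, once to $H$ and once to $\tilde H$, and subtract. The two kinetic operators differ by at most $C|k-K|$ in norm, so
$$
\Delta(k,z_1)-\Delta(K,z_1)\prec\lambda^{7/15}|k-K|.
$$
For $d(k)\le\lambda^{0.7}$ and $K$ the nearest node, this is $\prec\lambda^{1.1}$. Lemma 2 therefore gives $\Delta(k,z)+i\gamma\prec\lambda^{1.0015}$. Adding Lemma 1(c) proves (4).

## IV. LINEWIDTH AND DENSITY OF STATES

We now bound $\Gamma$ from below by exhibiting a resonance. Fix $0<\epsilon<S/200$.

*The potential.* Maximize $\sum_{x,y}\alpha(x)g_0(x,y)\beta(y)$ over real $\alpha,\beta$ of unit $\ell^{4/3}$ norm, supported respectively on the even and odd sites of a large cube. The maximum $\Lambda'$ tends to $\Lambda$ as the cube grows. For $\omega=\alpha+\beta$, the Lagrange condition is $g_0\omega=\Lambda'|\omega|^{-2/3}\omega$ on $Q=\mathrm{supp}\,\omega$. Thus the potential $v=-\omega/(g_0\omega)$ on $Q$ has action $\Lambda'^{-2}$, and $(v^{-1}+g_0)\omega=0$ on $Q$.

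If the matrix $\sum_x\omega(x)\Omega(x)$ vanishes, change $\omega$ slightly at one site and redefine $v$ by the same formula. We obtain a fixed $v$, with action within $\epsilon$ of $S$, for which this matrix is nonzero.

Let $G_0$ be the $Q\times Q$ block of the clean infinite-volume Green function at zero energy and twist $k$. Let $P$ project onto the kernel of $v^{-1}+G_0$. This kernel contains the columns of $e^{-ik\cdot x}\omega(x)\Omega(x)$. Hence $P1\ne0$ for all $k$ in a neighborhood of $0$. Fix such a $k$.

*The environment.* Let $g$ and $b$ be the restrictions to $Q$ of $G(z_1)$ and $(G(z_1)1)A$, where $G$ is computed with $V_Q$ set to zero. They are independent of $V_Q$. With probability tending to one,
$$
g=G_0+o(1),\qquad b=1+o(1),\qquad0<\mathrm{Im}\,g\le C\eta_1M^2.\tag{15}
$$
To verify this, note that with probability tending to one no site within $2R_1$ of $Q$ is rare. The columns of $G(z_1)$ and $\tilde G(z_1)$ on $Q$ then agree up to negligible errors, and have norm at most $3M$. The mean of $\tilde G_{QQ}$ tends to $G_0$ by Lemma 1(c). Its variance is $O(W^2M^4)$ by the Gaussian Poincaré inequality. Also $\psi\to1$ by Lemma 1(b) and (14). Finally, removing $V_Q=o(1)$ is a small perturbation of finite rank. The last bound in (15) follows from $\mathrm{Im}\,G=\eta_1G^*G$.

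*The resonance.* Consider the event
$$
V_Q^{-1}=v^{-1}+y+s,\qquad y\perp1,\quad|y|\le W,\quad|s|\le s_0.
$$
For small fixed $s_0$, the density of $(y,s)$ on this event lies between $e^{-(S\pm2\epsilon)/W^2}$. The resolvent identity gives $V_Q\psi_Q=(V_Q^{-1}+g)^{-1}b$.

The function
$$
m(s)=-\mathrm{tr}\,b^*(v^{-1}+y+s+g)^{-1}b
$$
maps the upper half-plane to itself. By (15), it converges there to a function with a pole of weight $|P1|^2$ at $s=0$. Weak convergence of the associated measures gives
$$
\int_{-s_0}^{s_0}\mathrm{Im}\,m(s)\,ds\ge c>0.
$$
For real $s$,
$$
\mathrm{Im}\,m=\mathrm{tr}\,(V_Q\psi_Q)^*(\mathrm{Im}\,g)(V_Q\psi_Q)\le C\eta_1M^2|\psi_Q|^2.
$$
This event therefore contributes at least $cM^{-2}W^{|Q|}e^{-(S+2\epsilon)/W^2}$ to $\eta_1\mathbb E|\psi_Q|^2$. Its contribution to $\eta_1\mathbb E|\tilde\psi_Q|^2$ is $\prec\eta_1e^{-(S-2\epsilon)/W^2}$, which is much smaller. By (12), for small $W$,
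$$
\mathrm{tr}\,\Gamma(k)\ge e^{-(S+3\epsilon)/W^2}.\tag{16}
$$

*The DOS.* Define
$$
\rho_0=\frac1\pi\int\frac{d^3k}{(2\pi)^3}\frac{\mathrm{tr}\,\Gamma(k)}{d(k)^2}.\tag{17}
$$
Since $\epsilon$ is arbitrary, (13), (16), and Fatou's lemma prove (3).

For part (b) of the theorem, use $\mathrm{Im}\,\mathcal G=\mathcal G^*(-\mathrm{Im}\,A)\mathcal G$. By (13) and Lemma 1(c), $-\mathrm{Im}\,A=\Gamma+O(\eta)$. The region $d\le4\lambda^{0.7}$ contributes at most $C\lambda^{2.1}/\eta=o(\rho_0)$, because $|\mathcal G|\le C/\eta$.

Outside that region $|\mathcal G|\le C/d$, so the $O(\eta)$ term integrates to $O(\eta)$. The part of the $\Gamma$ term with $d\le\lambda^{0.6}$ is $\prec\lambda^{1.6}$, and so is the same part of (17). For $d\ge\lambda^{0.6}$ we have $\mathcal G\mathcal G^*=(1+o(1))d^{-2}$, which gives (17). This completes the proof of the theorem.

## V. DISCUSSION AND CONCLUSION

The limit in (4) is the averaged Green function of Weyl fermions in Lloyd's model [15], whose potential has a Cauchy distribution. There is a simple interpretation, which the proof does not use. A resonance scatters with amplitude inversely proportional to its detuning, and the detuning is locally uniformly distributed. Rare regions therefore turn weak Gaussian disorder into a still weaker potential with Cauchy tails, and such a potential is relevant at the node.

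Equation (12) defines $\gamma$ at the broadening $\eta_1$, where the range $R_1$ is far below the spacing of rare regions. Lemma 2 shows that this local quantity gives the true linewidth up to an exponentially small relative error. For the averaged Green function of this model, that justifies treating rare regions one at a time, even at $|E|\lesssim\rho_0$.

The theorem has limitations. It holds for $\eta\ge\lambda^{1.001}$ and does not take $\eta\to0$ at fixed $W$. By (4), however, any narrower peak in the nodal line has weight at most $\lambda^{0.001-o(1)}$. We have not computed prefactors, so $\gamma/\rho_0$ is determined only up to a factor $e^{o(1/W^2)}$. We make no claim about transport, or about the avoided critical region near $W\approx0.75$. The exponents $0.7$ and $1.001$ are not optimized.

To conclude, the nodal quasiparticles of this model do not survive weak Gaussian disorder. They decay exponentially, with a lifetime $\exp[(S+o(1))/W^2]$ set by the same rare regions that produce the background DOS.

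## APPENDIX A: THE REFERENCE SYSTEM

**1. Fluctuations.** Suppose $\|\tilde G(z)\|_*\le2M$ w.o.p., and write $\partial_y=\partial/\partial V_y$. Let $u(x)$ take values in a Hilbert space, have a translation-covariant norm, and obey
$$
\partial_yu=-\tilde G(z)(\partial_y\tilde V)u+r_y.
$$
Put $r^2=\sum_y|r_y(0)|^2$. We claim that for $p\ge2$, up to a negligible term,
$$
\|u-\mathbb Eu\|_p\le C_pW(M\|u\|_p+\|r\|_p).\tag{A1}
$$

The Gaussian Poincaré inequality in $L^p$ [16] bounds the left side by $C_pW\|(\sum_y|\partial_yu(0)|^2)^{1/2}\|_p$. By (P2), the first term of $\partial_yu$ contributes at most $4(\sum_y|\tilde G_{0y}|^2|u(y)|^2)^{1/2}$. On the translation-invariant event $\|\tilde G\|_*\le2M$, Jensen's inequality gives
$$
\Big(\sum_y|\tilde G_{0y}|^2|u(y)|^2\Big)^{p/2}\le(2M)^{p-2}\sum_y|\tilde G_{0y}|^2|u(y)|^p.
$$
Shifting $y$ to the origin bounds the expectation by $(2M)^p\|u\|_p^p$. This proves (A1).

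For $u=\tilde\psi_z$ we have $r=0$. Since $WM\to0$, we get $\|\tilde\psi_z-1\|_p\le C_pWM$, and hence $\mathrm{Im}\,\tilde A=-\eta(1+O(W^2M^2))$.

In (6), the terms linear in $\tilde\psi-1$ have zero mean. Therefore, if the hypothesis holds at both points,
$$
\tilde A(k,z)-\tilde A(k',z')=h(k)-h(k')-z+z'+O\big(W^2M^2(|k-k'|+|z-z'|)\big).\tag{A2}
$$
Taking $k'$ to be the nearest node and $z'=i\eta$, and using (S), gives the bounds of Lemma 1(c).

**2. Induction on the imaginary axis.** We show that $\|\tilde G(i\eta)\|_*\le M$ w.o.p. for $\lambda^{0.7}\le\eta\le2$. This is trivial at $\eta=2$. The norm decreases with $\eta$, and halving $\eta$ at most doubles it.

Put $\ell=\log(1/W)$. Assume that at the current $\eta$, for every twist, $\|\tilde G\|_*\le2M$ outside an event of probability at most $e^{-\ell^2/4W^2}$. We improve $2M$ to $M$.

For deterministic $f$, we have $\mathbb E\|\tilde Gf\|_2^2=\eta^{-1}\mathrm{Im\,tr}\,f^*(\mathbb E\tilde G)f$. By step 1, the symbol of $\eta^{-1}\mathrm{Im}\,\mathbb E\tilde G$ is at most $C(d+\eta)^{-2}$. Splitting the momentum sum at $d=R^{-2/3}$ gives
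$$
\mathbb E\|\tilde Gf\|_2^2\le C\big(R^{-2/3}\|f\|_1^2+R^{4/3}\|f\|_2^2\big).\tag{A3}
$$

Fix $x$, and let $v$ be the restriction of $\tilde V$ to the cube $Q_x$ of radius $\lfloor R/2\rfloor$ about $x$. Locally we may gauge away the twist and use the scalar basis. By (2) and (P1), $\omega=(1+vg_0)^{-1}\delta_x$ exists, is supported in $Q_x$, and has $\ell^{4/3}$ norm at most $C/\kappa$.

The kernel of $g_0$ is dominated by a function in $\ell^{8/5}$. Hence $vg_0$ maps $\ell^{4/3}\to\ell^{8/7}\to\ell^1$ with bounded norms. From $\omega=\delta_x-vg_0\delta_x+(vg_0)^2\omega$ we get $\|\omega\|_1\le C/\kappa$. Thus $\varphi=g_0\omega$ solves $(H_0+v)\varphi=\delta_x$, and $\|\varphi\|_2\le C/\kappa$.

Choose a cutoff $0\le\chi\le1$ supported in $Q_x$, with $\chi(x)=1$ and $|\nabla\chi|\le C/R$. Then
$$
\tilde G\delta_x=\chi\varphi+i\eta\tilde G\chi\varphi-\sum_{u\in Q_x}\omega(u)\tilde Gf_u,\qquad f_u=[H_0,\chi]g_0\delta_u.
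$$
Consequently
$$
\|\tilde G\delta_x\|_2\le C_1\kappa^{-1}\big(1+\max_u\|\tilde Gf_u\|_2\big).\tag{A4}
$$

The $f_u$ are deterministic, with $\|f_u\|_1\le C$ and $\|f_u\|_2\le C/R$. By (A3), the set of potentials with $\|\tilde Gf_u\|_2\le CR^{-1/3}$ has probability at least $1/2$. By Gaussian isoperimetry [17], $V$ lies within $\ell^2$ distance $\ell$ of this set, except with probability $e^{-\ell^2/2W^2}$.

If $V^0$ is such a nearby potential and $\|\tilde G[V]\|_*\le2M$, the resolvent identity and (P2) give
$$
\|\tilde G[V]f_u\|_2\le\big(1+2M\|\tilde V-\tilde V^0\|_2\big)\|\tilde G[V^0]f_u\|_2\le C(1+8M\ell)R^{-1/3}<1.
$$
So (A4) gives $\|\tilde G\|_*\le M$, with $C_0=2C_1$. Each halving adds at most $L^3|B|e^{-\ell^2/2W^2}$ to the failure probability. There are $O(W^{-2})$ halvings, so the induction closes.

**3. Extension to $\mathcal D$.** For $\lambda^{0.7}\le\theta\le1$, put $Y=\tilde G(i\theta)-\tilde G(2i\theta)$. Then
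$$
\partial_yY=-\tilde G(i\theta)(\partial_y\tilde V)Y-Y(\partial_y\tilde V)\tilde G(2i\theta).
$$
Let $u(x)$ be the $x$th row of $Y$. Equation (A1) applies with $r\le CM|u(0)|$ w.o.p., so $u\prec|\mathbb Eu|$ up to a negligible term. By (A2),
$$
|\mathbb Eu|^2\le CL^{-3}\sum_q\frac{\theta^2}{(d(k+q)+\theta)^4}\le C\theta.
$$
The spectral measure $\nu_x$ of $\tilde H$ at any site therefore obeys
$$
\nu_x([-\theta,\theta])\le10\theta^2\|Y\|_*^2\prec\theta^3.
$$

For $z\in\mathcal D$, splitting the spectrum at $|e|=2\lambda^{0.7}$ and then dyadically gives
$$
\|(\tilde G(z)-\tilde G(z_1))\delta_x\|_2^2=\int\frac{|z-z_1|^2\,d\nu_x(e)}{|e-z|^2(e^2+\eta_1^2)}\prec\frac{\lambda^{2.1}}{\eta^2}+\eta_1\prec\eta_1.
$$
This proves Lemma 1(a). Step 1 now gives (c) and the first part of (b).

Finally, $u=\tilde\psi_z-\tilde\psi_{z_1}$ has mean zero. It obeys (A1) with $r_y=-(\tilde G(z)-\tilde G(z_1))(\partial_y\tilde V)\tilde\psi_{z_1}$, for which $r\prec\eta_1^{1/2}$. This completes Lemma 1.

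## APPENDIX B: AVERAGING OVER A RESONANCE

We prove Lemma 2. Write $\psi=\psi_z$, $N=\|\psi\|_2\ge1$, and $F=\tilde\psi_\zeta(0)^*U_0$.

Let $V'$ be $V$ with the variables in $B$ resampled. Primes denote quantities computed from $V'$, and $\mathbb E'$ averages over $V'_B$. Put $D=V'-V$. For a matrix $X$ on $B$ with $\mathrm{Im}\,X>0$, define
$$
\mathcal R_\delta(X)=(X^{-1}+D-i\delta)^{-1},\qquad\Theta(F,X,\delta)=\mathbb E'\big[F'e_0^*(1-\mathcal R_\delta(X)D)\big],
$$
where $e_0^*$ evaluates at the origin. The operator norm of $\mathcal R_\delta$ is at most $1/\delta$.

The resolvent identity gives $G'_{BB}=\mathcal R_0(G_{BB})$ and $\psi'_B=(1-G'_{BB}D)\psi_B$. Since $V'$ has the same law as $V$,
$$
\langle\tilde\psi_\zeta,U\psi\rangle=\mathbb E\big[\Theta(F,G_{BB},0)\psi_B\big].\tag{B1}
$$
The factor $U_0'$ depends only on $V'_B$ and vanishes unless the origin is rare for $V'$. By (8), every average $\mathbb E'$ below therefore supplies a factor $\prec\lambda$.

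**1. Inserting absorption.** This step is a form of spectral averaging [9]. If $\mathrm{Im}\,Z<0$, then $(Z+s)^{-1}=i\int_0^\infty e^{-i\tau(Z+s)}d\tau$, and the exponentials are contractions. For $f\in H^1(\mathbb R)$, Cauchy–Schwarz and Plancherel give, in operator norm,
$$
\Big\|\int f(s)\big[(Z+s)^{-1}-(Z+s-i\delta)^{-1}\big]ds\Big\|\le\int_0^\infty|\hat f(\tau)|\min(1,\delta\tau)\,d\tau\le C\delta^{1/2}\|\partial_sf\|_{L^2}.
$$

Write $V'_B=v^\perp+s$, where $s$ is the mean over $B$. Apply this bound with $Z=G_{BB}^{-1}+v^\perp-V_B$, and with $f$ any entry of $p_W(V'_B)F'D_y$ for $y\in B$.

The function $U'_0$ is Lipschitz. By Lemma 1, $\tilde\psi'_\zeta(0)\prec1$ and $\partial_s\tilde\psi'_\zeta(0)\prec1$. So (8) gives $\int dv^\perp\|\partial_sf\|_{L^2}\prec\lambda$. The exceptional events contribute negligibly, by Cauchy–Schwarz in $v^\perp$. Hence, for $0<\delta\le1$,
$$
\|\Theta(F,G_{BB},0)-\Theta(F,G_{BB},\delta)\|_2\prec\lambda\delta^{1/2}.\tag{B2}
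$$

Taking $\delta=1$ shows that (B1) is $\prec\lambda N$, and in particular $\Delta\prec\lambda N$. The Ward identity gives $\eta N^2=-\mathrm{tr\,Im}\,A\le C(\eta+|\Delta|)$. Therefore
$$
N\prec1+\lambda/\eta\prec\lambda^{-0.001}.\tag{B3}
$$
From now on $\delta=\lambda^{1/200}$.

**2. Replacing the environment.** Put $\xi=\min(1,|G_{BB}(z)-\tilde G_{BB}(z_1)|)$ and $J_\pm=|U\tilde G(E\pm i\eta)1_B|$. The identity $G-\tilde G=-\tilde GU\tilde G+\tilde GUGU\tilde G$ gives
$$
|G_{BB}-\tilde G_{BB}|\prec J_++J_+J_-/\eta.
$$

The probability of a rare site within $2R_1$ of the origin is $\prec\lambda R_1^3=\lambda^{4/5}$. On the complementary event, translation invariance bounds the mean of $J_\pm^2$ by
$$
|B|\,\mathbb E\Big[U_0^2\sum_{|x|>R_1}|\tilde G_{0x}(E\pm i\eta)|^2\Big]\prec\lambda\eta_1.
$$
Here we used Lemma 1(a) and the fact that $\tilde G(z_1)$ is negligible beyond $R_1$. Also $\tilde G_{BB}(z)-\tilde G_{BB}(z_1)\prec\eta_1$, by the first resolvent identity. Hence $\mathbb E\xi^2\le\mathbb E\xi\prec\eta_1\lambda^{-0.001}$.

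With $D_\delta=D-i\delta$, we have the identity
$$
\mathcal R_\delta(X)-\mathcal R_\delta(\hat X)=(1-\mathcal R_\delta(X)D_\delta)(X-\hat X)(1-D_\delta\mathcal R_\delta(\hat X)).\tag{B4}
$$
Together with the bound $1/\delta$, it shows that replacing $G_{BB}(z)$ by $\tilde G_{BB}(z_1)$ changes $\mathcal R_\delta$ by an amount $\prec\delta^{-2}\xi$.

Define $F_1=\tilde\psi_{z_1}(0)^*U_0$ and $\Theta_1=\Theta(F_1,\tilde G_{BB}(z_1),\delta)$. Neither depends on $z$ or $\zeta$. By (B2), Lemma 1(b), and the last bound,
$$
\|\Theta(F,G_{BB},0)-\Theta_1\|_2\prec\lambda\big(\delta^{1/2}+\delta^{-1}\eta_1^{1/2}+\delta^{-2}\eta_1^{1/2}\lambda^{-0.0005}\big)\prec\lambda^{1.0025}.\tag{B5}
$$

**3. Replacing the incoming wave.** Let $w=\psi-\tilde\psi_z$. Translating each site of $B$ to the origin, we may write $\mathbb E[\Theta_1w_B]=\langle\vartheta,w\rangle$ for a field $\vartheta$.

Equation (B4) and Lemma 1 give $\partial_y\vartheta(x)\prec\lambda\delta^{-2}$. This derivative is negligible for $|x-y|>2R_1$, because $\Theta_1$ involves only the energy $z_1$. By Schur's test, the Jacobian of $\vartheta$ has operator norm $\prec\lambda\delta^{-2}R_1^3=\lambda^{0.79}$.

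Introduce the mean-zero field
$$
\phi=\tilde G(\bar z)\vartheta-\tilde\psi_{\bar z}\,\mathbb E[\tilde G(\bar z)\vartheta].
$$
It obeys (A1) at $\bar z$ with $r_y=\tilde G(\bar z)\partial_y\vartheta$, so $\phi\prec\lambda^{0.79}$.

The fields $(\tilde H-\bar z)\phi$ and $\vartheta$ differ by a constant. Since $w$ and $\phi$ both have mean zero, (11) gives
$$
\langle\vartheta,w\rangle=\langle\phi,(\tilde H-z)w\rangle=-\langle\phi,U\psi\rangle.
$$
By Hölder's inequality,
$$
|\langle\vartheta,w\rangle|\le\|\phi\|_4\|U_0\|_4N\prec\lambda^{1.04}N.\tag{B6}
$$

Finally, put $T(k)=\mathbb E[\Theta_1\tilde\psi_{z_1,B}]$. By Lemma 1(b), replacing $\tilde\psi_z$ by $\tilde\psi_{z_1}$ costs an amount $\prec\lambda\delta^{-1}\eta_1^{1/2}\prec\lambda^{1.01}$. Combining this with (B1), (B5), (B6), and (B3) gives
$$
\langle\tilde\psi_\zeta,U\psi_z\rangle-T(k)\prec\lambda^{1.0025}N\prec\lambda^{1.0015}.
$$
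At $z=z_1$ we have $N\prec1$, so (B1) is $\prec\lambda$ and hence $T\prec\lambda$. This proves Lemma 2.
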